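\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\Op}[1]{\mathrm{Op}^w_h(#1)}
\newcommand{\T}{\mathcal{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Pb}{(\overline{\Psi})}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{$L^p$-bounds for eigenfunctions of non-self-adjoint operators\\ and the Nirenberg--Treves condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

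\begin{document}
\maketitle

\begin{abstract}
We extend the sharp $L^p$-bounds of Sogge and of Koch, Tataru and Zworski for eigenfunctions and quasimodes to complex principal symbols satisfying the Nirenberg--Treves condition (P). For symbols that are even in the momentum, such as those of Schr\"odinger operators with complex potentials, we show that (P) is also necessary. Likewise, a differential operator of principal type with complex coefficients and a curved characteristic cone satisfies the sharp Strichartz estimate if and only if it is locally solvable. For general symbols, condition $\Pb$ is necessary but not sufficient. At double characteristics we obtain the optimal bounds, including the endpoint $p=2n/(n-2)$, assuming only that the symbol has non-negative real part and an invertible Hessian in the momentum.
\end{abstract}

\tableofcontents

\section{Introduction and Statement of Results}

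The starting point of this paper is the work of Krupchyk and Uhlmann \cite{KU} and of White \cite{W} on $L^p$-norms of eigenfunctions of non-self-adjoint operators
\begin{equation}
P=\Op{p_0+hp_1}\quad\text{on }\R^n,\qquad 0<h\le1.
\end{equation}
Here $p_0,p_1\in S(m)$ for an order function $m\geq 1$, and $p_0$ is complex-valued and independent of $h$. Our semiclassical notation is that of \cite{Z}. Both papers assume that $\Re p_0\ge0$ is elliptic at infinity and vanishes at just one point, where $p_0=dp_0=0$. They prove that normalized eigenfunctions with eigenvalues $\OO(h)$ satisfy
\begin{equation}\label{osc}
\norm{u}_{L^p}\le Ch^{\frac n{2p}-\frac n4}.
\end{equation}
In \cite{KU} the Hessian of $\Re p_0$ is positive definite. In \cite{W} the symbols are analytic, and the quadratic part of $p_0$ need only be elliptic along its singular space.

For real $p_0$ there is a general theory, due to Sogge \cite{So} and to Koch, Tataru and Zworski \cite{KTZ}. It allows $p_0$ to have a large zero set and requires only curvature in the momentum variables. Our aim is to find what must be assumed of a complex symbol for that theory to remain true.

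The theory is microlocal and applies to quasimodes. Given $2\le p\le\infty$ and $\delta\ge0$, we say that \emph{$E(p,\delta)$ holds at $\rho_0=(x_0,\xi_0)$} if there is $\chi\in C_0^\infty(\R^{2n})$, equal to $1$ near $\rho_0$, such that for small $h$
\begin{equation}\label{E}
\norm{\Op\chi u}_{L^p}\le Ch^{-\delta}\big(\norm u_{L^2}+h^{-1}\norm{Pu}_{L^2}\big),\qquad u\in\mathcal S(\R^n).
\end{equation}
If we apply (\ref{E}) to $\Op{\tilde\chi}u$, with $\tilde\chi$ supported in the interior of $\{\chi=1\}$, the symbolic calculus shows that $\chi$ may be replaced by $\tilde\chi$. It also shows that $E(p,\delta)$ depends only on the germ of $p_0$ at $\rho_0$, up to a smooth non-vanishing factor. Where $p_0\neq0$, it holds as soon as $\delta\ge\frac n2-\frac np-1$. If $p_0$ is elliptic at infinity, then eigenfunctions with eigenvalues $\OO(h)$ are microlocalized to a compact set (compare \cite[Section 2]{W}). In that case $E(p,\delta)$ at every point gives the global bound $\norm u_{L^p}\le Ch^{-\delta}\norm u_{L^2}$ for them.

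We first consider simple characteristics:
\begin{equation}\label{simple}
n\ge2,\qquad p_0(\rho_0)=0,\qquad \p_\xi p_0(\rho_0)\ne0.
\end{equation}
The \emph{curvature rank} at $\rho_0$ is the rank of the complex quadratic form $\p_\xi^2p_0(\rho_0)$ on the hyperplane $\{\zeta\in\C^n:\p_\xi p_0(\rho_0)\cdot\zeta=0\}$. It is unchanged when $p_0$ is multiplied by a non-vanishing function. For real $p_0$, it counts the non-zero principal curvatures of $\{\xi:p_0(x_0,\xi)=0\}$. We shall use the following known result \cite[Theorem 2]{KT}; see also \cite{So,KTZ}:
\begin{equation}\label{real}
\begin{gathered}
\text{if $p_0$ is real, satisfies (\ref{simple}), and has curvature rank at least $\ell\ge1$,}\\
\text{then $E\big(p,\tfrac{n-1}2-\tfrac np\big)$ holds at $\rho_0$ for $\tfrac{2(\ell+2)}\ell\le p\le\infty$.}
\end{gathered}
\end{equation}
For $\ell=n-1$, interpolation with $L^2$ gives Sogge's optimal exponents
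\[
\delta(p)=\begin{cases}\frac{n-1}2\big(\frac12-\frac1p\big),&2\le p\le p_*,\\[2pt] \frac{n-1}2-\frac np,&p_*\le p\le\infty,\end{cases}
\qquad p_*=\frac{2(n+1)}{n-1}.
\]

Next we recall two conditions from the theory of local solvability. Let $e$ be smooth, with $e(\rho_0)\ne0$ and $d\Re(ep_0)(\rho_0)\ne0$.
\begin{enumerate}
\item \emph{Condition $\Pb$ holds near $\rho_0$} if, in some neighborhood of $\rho_0$, the function $\Im(ep_0)$ never changes sign from $+$ to $-$ along an oriented null bicharacteristic of $\Re(ep_0)$.
\item \emph{Condition} (P) \emph{holds near $\rho_0$} if, in some neighborhood of $\rho_0$, it does not change sign at all along these curves.
\end{enumerate}
Neither condition depends on the choice of $e$; see \cite{NT} and \cite[Lemma 26.4.10]{H}. Our main result is the following.

\begin{theorem}\label{main}
Assume (\ref{simple}), and assume that the curvature rank at $\rho_0$ is $n-1$.
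\begin{enumerate}
\item[(a)] If {\rm(P)} holds near $\rho_0$, then $E(p,\delta(p))$ holds at $\rho_0$ for $2\le p\le\infty$. More generally, if $Pu=f_1+f_2$, $\delta=\delta(p)$ and $1/p+1/p'=1$, then
\begin{equation}\label{strong}
\norm{\Op\chi u}_{L^p}\le Ch^{-\delta}\big(\norm u_{L^2}+h^{-1}\norm{f_1}_{L^2}+h^{-1-\delta}\norm{f_2}_{L^{p'}}\big).
\end{equation}
\item[(b)] If $E(p,\delta(p))$ holds at $\rho_0$ for one $p\in(2,p_*]$, then $\Pb$ holds near $\rho_0$.
\item[(c)] Suppose that $p_0(x,-\xi)=p_0(x,\xi)$. Then $E(p,\delta(p))$ holds at both points $(x_0,\pm\xi_0)$ for all $p\in[2,\infty]$ if and only if {\rm(P)} holds near $\rho_0$.
\item[(d)] For every $n\ge2$ there is a symbol satisfying the assumptions of the theorem and $\Pb$ for which $E(p,\delta(p))$ fails at $\rho_0$ for all $p\ge p_*$.
\end{enumerate}
\end{theorem}

The principal symbol of a differential operator is even or odd in $\xi$. For these operators we therefore get a complete answer.

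\begin{theorem}\label{diff}
Let $A$ be a differential operator of order $k\geq1$ with smooth complex coefficients in an open set $\Omega\subset\R^n$, $n\ge3$. Suppose that at each zero of the principal symbol $a_k$ in $\Omega\times(\R^n\setminus0)$ we have $\p_\xi a_k\ne0$, and that the curvature rank there has its largest possible value $n-2$. Then the Strichartz estimate
\begin{equation}\label{str}
\norm u_{W^{k-1,\frac{2n}{n-2}}}\le C_K\big(\norm{Au}_{H^{1/2}}+\norm u_{H^{k-1/2}}\big),\qquad u\in C_0^\infty(K),
\end{equation}
holds for every compact $K\subset\Omega$ if and only if {\rm(P)} holds near each of these zeros.
\end{theorem}

By the theorems of Nirenberg and Treves \cite{NT} and of Beals and Fefferman \cite{BF}, the last condition is equivalent to local solvability of $A$ near every point of $\Omega$.

Our third result covers double characteristics, under the sign condition of \cite{KU,W}.

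\begin{theorem}\label{double}
Let $n\ge1$. Assume that $p_0(\rho_0)=0$, that $\Re p_0\ge0$ near $\rho_0$, and that $\det\p_\xi^2p_0(\rho_0)\ne0$. Then $E(p,\frac n4-\frac n{2p})$ holds at $\rho_0$ for
\[
2\le p\le\tfrac{2n}{n-2}\ \ (n\ge3),\qquad 2\le p<\infty\ \ (n=2),\qquad 2\le p\le\infty\ \ (n=1).
\]
If $n\ge3$ and $\frac{2n}{n-2}\le p\le\infty$, then $E(p,\frac{n-1}2-\frac np)$ holds at $\rho_0$.
\end{theorem}

The first exponent is attained by the ground state of the harmonic oscillator. The second cannot be lowered for $p_0=i(|\xi|^2-|x|^2)$ at the origin, which is a limit of points where Sogge's exponent is optimal.

\begin{example}
Let $P=-h^2\Delta+V(x)$, $n\ge2$, with $V$ smooth and complex-valued. Suppose that $V(x_0)$ is real and negative. Then \emph{Sogge's bounds hold at all points over $x_0$ if and only if $\Im V\ge0$ near $x_0$ or $\Im V\le0$ near $x_0$.} Indeed, either sign condition implies (P). Conversely, any two points close to $x_0$ are joined by a short geodesic of the metric $-\Re V\,dx^2$, hence by a short null bicharacteristic of $|\xi|^2+\Re V$. If $\Im V$ takes both signs arbitrarily near $x_0$, then by compactness (P) fails near some characteristic point over $x_0$, and Theorem \ref{main}(c) applies. If $\Im V$ has one sign, then Theorem \ref{double}, applied to $\pm iP$, also covers turning points and arbitrarily degenerate critical points of $V$. The same theorem applies to $P$ when $\Re V\ge0$.
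\end{example}

\begin{example}
The symbol $|\xi|^2-1+iw(x)\xi_1\xi_2$ satisfies (P) for every smooth $w\ge0$, and it has curvature rank $n-1$ where $w$ is small. Its imaginary part takes both signs and may vanish to infinite order.
\end{example}

\begin{remark}
The closest earlier results that we know of are those of Koch and Tataru \cite{KT} and of Dos Santos Ferreira \cite{DSF}. They concern principally normal symbols, for which $|\{\Re p_0,\Im p_0\}|\le C|p_0|$. This is much stronger than (P). It forces $\Im p_0$ to vanish identically on any null bicharacteristic of $\Re p_0$ on which it vanishes once, so in Example 1 it allows only $\Im V\equiv0$ near $x_0$. For smooth symbols, (\ref{strong}) extends the estimate of \cite[Theorem 3(a)]{KT} from principal normality to (P). The paper \cite{KT} also treats $C^2$ coefficients and obtains better exponents for curved characteristic sets of codimension two. We do not address these questions.

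Nor do we obtain a characterization for symbols without symmetry. There $\Pb$ is not sufficient, by (d), and (P) is not necessary. For instance, if $p_0=\xi_1+|\xi'|^2+ix_1$, then $\norm{\Op{\Re p_0}u}_{L^2}\le\norm{\Op{p_0}u}_{L^2}$, so (\ref{real}) applies.
\end{remark}

\begin{remark}
Theorem \ref{double} shows that, when $\p_\xi^2p_0$ is invertible, the bound (\ref{osc}) holds in the stated range of $p$ without analyticity, without an isolated zero, and without any hypothesis on the singular space. For $p_0$ purely imaginary it is a result of \cite{KTZ}. It does not contain the theorem of \cite{W}, which reaches all $1\le p\le\infty$ and allows $\p^2_\xi p_0$ to be singular.
\end{remark}

Let us describe the idea of the proof. Near a simple characteristic, $P$ reduces to $hD_t+\Op{a+ib}$ with $a,b$ real. Let $U(t)$ be the unitary propagator of the self-adjoint part, and put $v(t)=U(t)^*u(t)$. If $\p_tv$ were bounded in $L^2$, we would be back in the real case. Under (P) this is false. If $b=b(t)$ is positive for $t<0$ and zero for $t\ge0$, the solution $v=\exp(h^{-1}\int_0^tb)$ tends to a step function as $h\to0$. We prove instead that $v$ has bounded quadratic variation, which suffices to transfer $L^p$-bounds with $p>2$. This use of quadratic variation is due to Koch and Tataru \cite{KT}, whose bounds for it rest on a commutator estimate expressing principal normality. Our bound comes from a different source. When $b$ has one sign, the dissipated energy controls the variation in time of the FBI transform of $v$, separately at each point of phase space. The general case is reduced to this one by the decomposition of Beals and Fefferman \cite{BF}, followed by a dyadic decomposition around the hypersurfaces on which $b$ changes sign.

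Section 2 contains the variation estimate, and Section 3 derives the $L^p$-bounds from it. Section 4 proves the necessity statements and gives the counterexample. Section 5, which is independent of Sections 3 and 4, proves Theorem \ref{double}.

\section{Variation Bounds on the FBI Transform Side}

In this section $d\ge1$, $X=(x,\xi)\in\R^{2d}$, $I$ is a compact interval, and $\sigma\in\C$ satisfies $\Re\sigma\ne0$. The symbols $F(t,X)$ and $b(t,X)$ are real, smooth and compactly supported in $I\times\R^{2d}$. Constants depend only on $d$, $I$, $\sigma$ and the stated bounds for $X$-derivatives. We write $F^w$ for the Weyl quantization in $X$ with $h=1$, and $\norm\cdot$ for the norm of $L^2(\R^d)$.

Let $\mathcal V$ be the space of right-continuous functions $v:I\to L^2(\R^d)$ for which
\[
\norm v_{\mathcal V}^2=\sup_t\norm{v(t)}^2+\sup_{t_0<\dots<t_N}\sum_j\norm{v(t_{j+1})-v(t_j)}^2<\infty.
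\]
For $f\in L^2(I\times\R^d)$ put
\[
\norm f_*=\sup_{\norm z_{\mathcal V}\le1}\Big|\int_I(f(t),z(t))\,dt\Big|\le|I|^{1/2}\norm f_{L^2(I\times\R^d)}.
\]
Let $\CC(F)$ be the best constant in
\begin{equation}\label{CF}
\norm v_{\mathcal V}\le\CC(F)\big(\norm v_{L^2(I\times\R^d)}+\norm{(\p_t+\sigma F^w)v}_*\big),
\end{equation}
where $v\in C^1(I;L^2)$ vanishes at both ends of $I$. Let $\CC_h(b)$ be the best constant when $F^w$ is replaced by $h^{-1}\Op b$. These constants are unchanged by a unitary conjugation independent of $t$, and in particular by an affine symplectic change of variables. Thus
\begin{equation}\label{scale}
\CC_h(b)=\CC\big(h^{-1}b(t,h^{1/2}X)\big).
\end{equation}
Adding to $F^w$ an operator of norm at most $M$ changes the best constant by a factor at most $1+CM$.

\begin{proposition}\label{var}
Suppose that $|\p_X^\alpha b|\le C_\alpha$ for all $\alpha$, and that
\begin{equation}\label{P}
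b(t,X)\,b(t',X)\ge0,\qquad t,t'\in I,\quad X\in\R^{2d}.
\end{equation}
Then $\CC_h(b)\le C$ for $0<h\le1$.
\end{proposition}

The proof occupies the rest of the section. We use the coherent states and the FBI transform
\[
\phi_X(y)=\pi^{-d/4}e^{i\xi\cdot y-|y-x|^2/2},\qquad \T f(X)=(2\pi)^{-d/2}(f,\phi_X).
\]
The map $\T:L^2(\R^d)\to L^2(\R^{2d})$ is an isometry, and the kernel of the projection $\Pi=\T\T^*$ has modulus $(2\pi)^{-d}e^{-|X-Y|^2/4}$. The Weyl symbol of $\T^*F\T$ is $F*\pi^{-d}e^{-|\cdot|^2}$. Hence, by Taylor's formula, if
\begin{equation}\label{two}
|\p_X^\alpha F|\le C_\alpha,\qquad|\alpha|\ge2,
\end{equation}
then $F^w-\T^*F\T$ has a symbol bounded in $S(1)$, and so it is bounded on $L^2$. If in addition $F\ge0$, then $|\nabla F|\le CF^{1/2}$, so $F^{1/2}$ and $(1+F)^{1/2}$ are uniformly Lipschitz in $X$.

\begin{proposition}\label{sign}
If $F$ satisfies (\ref{two}), and either $F\ge0$ everywhere or $F\le0$ everywhere, then $\CC(F)\le C$.
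\end{proposition}

\begin{proof}
We may replace $F^w$ by $\T^*F\T$. Put
\[
f=(\p_t+\sigma\T^*F\T)v,\qquad\mathcal E=\norm v_{L^2(I\times\R^d)}+\norm f_*,\qquad \tilde v=\T v,\qquad w=1+|F|.
\]
Since $v$ vanishes at the ends of $I$, we have $\Re\int(f,v)\,dt=\Re\sigma\iint F|\tilde v|^2\,dX\,dt$. Moreover
\[
\p_t\tilde v=\T f+r,\qquad r=-\sigma\Pi(F\tilde v).
\]
As $w^{1/2}\ge1$ is Lipschitz, Schur's test shows that $w^{-1/2}\Pi w^{1/2}$ is bounded on $L^2$. Using that $F$ has one sign, we conclude that
\begin{equation}\label{energy}
\iint\big(w|\tilde v|^2+w^{-1}|r|^2\big)\,dX\,dt\le C\iint w|\tilde v|^2\,dX\,dt\le C\big(\mathcal E^2+\mathcal E\norm v_{\mathcal V}\big).
\end{equation}

Fix a partition $(t_j)$ of $I$, and let $J_j=[t_j,t_{j+1})$. On the closure of $J_j$ define
\[
\mu_j(t,X)=\max\Big\{0,\ 1-\int_{t_j}^tw(s,X)\,ds,\ 1-\int_t^{t_{j+1}}w(s,X)\,ds\Big\}.
\]
For fixed $X$, this function takes values in $[0,1]$, equals $1$ at both endpoints, and has total variation at most $2$. Also $|\p_t\mu_j|\le w$ and $\int_{\{\mu_j>0\}}w\,dt\le2$. We integrate $\p_t(\mu_j\tilde v)$ over $J_j$ and use the Cauchy--Schwarz inequality. This gives
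\begin{equation}\label{incr}
|\tilde v(t_{j+1},X)-\tilde v(t_j,X)-c_j(X)|^2\le4\int_{J_j}\big(w|\tilde v|^2+w^{-1}|r|^2\big)\,dt,\qquad c_j=\int_{J_j}\mu_j\,\T f\,dt.
\end{equation}

To estimate the $c_j$, let $z(t,X)=\sum_j1_{J_j}(t)\mu_j(t,X)c_j(X)$. Consider the increments of $z(\cdot,X)$ along any partition. The squares of those within one interval $J_j$ add up to at most $4|c_j(X)|^2$. Each $J_j$ is involved in at most two of the other increments. Integrating in $X$, we find $\norm{\T^*z}_{\mathcal V}^2\le C\sum_j\norm{c_j}_{L^2}^2$. Therefore
\[
\sum_j\norm{c_j}_{L^2}^2=\int_I(f,\T^*z)\,dt\le C\norm f_*\Big(\sum_j\norm{c_j}_{L^2}^2\Big)^{1/2},
\]
so this sum is at most $C\mathcal E^2$. Now integrate (\ref{incr}) in $X$, sum over $j$, and use (\ref{energy}). Since $v$ vanishes at an endpoint, its increments also control its supremum. We obtain $\norm v_{\mathcal V}^2\le C(\mathcal E^2+\mathcal E\norm v_{\mathcal V})$, which proves the proposition.
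\end{proof}

By (\ref{scale}), this proves Proposition \ref{var} when $b$ has one sign. Taking $F=0$, we also see that $\CC(F)\le C(1+\sup_t\norm{F^w(t)}_{L^2\to L^2})$ for any $F$.

We next show that (\ref{CF}) can be localized. We use the Weyl calculus of \cite[Sections 18.4--18.6]{H}, which remains valid for symbols whose values are operators between Hilbert spaces. Let $g$ be a slowly varying, temperate metric on $\R^{2d}$ with Planck function $h_g\le1$.

\begin{proposition}\label{loc}
Let $F(t,\cdot)$ be bounded in $S(h_g^{-1},g)$. Let $\varphi_\nu,\psi_\nu$ be real symbols, independent of $t$ and bounded in $S(1,g)$. Suppose that $\psi_\nu\varphi_\nu=\varphi_\nu$, that the supports of the $\psi_\nu$ have bounded overlap, and that
\begin{equation}\label{frame}
\norm f^2\le2\sum_\nu\norm{\varphi_\nu^wf}^2,\qquad f\in L^2(\R^d).
\end{equation}
Then $\CC(F)\le C\sup_\nu\CC(\psi_\nu F)$, where $C$ depends also on the overlap and on the structure constants of $g$.
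\end{proposition}

\begin{proof}
The $\ell^2$-valued symbol $(\varphi_\nu)_\nu$ belongs to $S(1,g)$. Hence $(f_\nu)\mapsto\sum\varphi_\nu^wf_\nu$ is bounded from $\ell^2(L^2)$ to $L^2$, and so $\norm{\sum\varphi_\nu^wz_\nu}_{\mathcal V}^2\le C\sum\norm{z_\nu}_{\mathcal V}^2$ for finite sums. By duality,
\begin{equation}\label{dual}
\sum_\nu\norm{\varphi_\nu^wf}_*^2\le C\norm f_*^2.
\end{equation}
The diagonal symbol $\operatorname{diag}(\psi_\nu F)$ belongs to $S(h_g^{-1},g)$. In $R_\nu=(\psi_\nu F)^w\varphi_\nu^w-\varphi_\nu^wF^w$ the leading terms cancel. Thus $(R_\nu)_\nu$ has an $\ell^2$-valued symbol in $S(1,g)$, and $\sum\norm{R_\nu f}^2\le C\norm f^2$. Finally, (\ref{frame}) gives $\norm v_{\mathcal V}^2\le2\sum\norm{\varphi_\nu^wv}_{\mathcal V}^2$, while
\[
(\p_t+\sigma(\psi_\nu F)^w)\varphi_\nu^wv=\varphi_\nu^w(\p_t+\sigma F^w)v+\sigma R_\nu v.
\]
It remains to apply (\ref{CF}) for $\psi_\nu F$ to $\varphi_\nu^wv$ and to sum the squares using (\ref{dual}).
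\end{proof}

The following case contains all the changes of sign that we shall meet.

\begin{proposition}\label{hyper}
Let $\beta(X)$ be real and smooth for $|X|\le1$, with $\beta(0)=0$ and $|\nabla\beta(0)|\ge1/4$. There is $\eps_1>0$, depending only on $d$ and on bounds for the derivatives of $\beta$, with the following property. If $b$ is supported in $|X|\le\eps_1$, $|\p_X^\alpha b|\le C_\alpha$ for all $\alpha$, and $\beta b\ge0$, then $\CC_h(b)\le C$ for $0<h\le1$.
\end{proposition}

\begin{proof}
After an orthogonal symplectic change of variables, $\nabla\beta(0)$ points in the positive $\xi_1$-direction. By the implicit function theorem, $\beta$ is a positive multiple of $\xi_1+r(x,\xi')$ in a ball of fixed size. Here $r(0)=0$ and $dr(0)=0$, and we may take $r\in C_0^\infty$ with uniform bounds. Since $\beta b\ge0$, the symbol $b$ vanishes where $\xi_1+r=0$. By Taylor's formula $b=c\,(\xi_1+r)$, where $c\ge0$ has the same support as $b$ and has uniformly bounded $X$-derivatives.

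We first remove $r$. Let $\beta_\theta=\xi_1+\theta r$ for $0\le\theta\le1$, and put
\[
G_\theta(X)=\int_0^{x_1}r\big(\exp(-sH_{\beta_\theta})X\big)\,ds.
\]
Because $H_{\beta_\theta}x_1=1$, we have $H_{\beta_\theta}G_\theta=r$. Also $G_\theta=\OO(|X|^3)$. Cut $G_\theta$ off outside the unit ball, leaving it unchanged for $|X|\le1/2$, and let $\kappa_\theta$ be the flow of the non-autonomous field $H_{G_\theta}$. This flow fixes $0$ and is uniformly bi-Lipschitz. Along trajectories in $|X|<1/2$ we have $\p_\theta(\beta_\theta\circ\kappa_\theta)=(r-H_{\beta_\theta}G_\theta)\circ\kappa_\theta=0$. If $\eps_1$ is small, it follows that $b\circ\kappa_1=(c\circ\kappa_1)\xi_1$. By Egorov's theorem, the unitary propagator of $\Op{G_\theta}$ conjugates $\Op b$ to $\Op{b\circ\kappa_1}+\OO(h)$. We may therefore assume that $b=c\,\xi_1$, with $c\ge0$ supported in $|X|\le1$.

Then $h^{-1}\Op b=F^w$ with $F=c(t,x,h\xi)\xi_1$. On the support of $F$ we have $h\le2\br{\xi_1}^{-1}$. Hence $F$ is bounded in $S(\br{\xi_1},g)$ for the slowly varying, temperate metric
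\[
g=|dx|^2+\br{\xi_1}^{-2}|d\xi|^2,\qquad h_g=\br{\xi_1}^{-1}.
\]
We apply Proposition \ref{loc} to a dyadic partition $\sum\varphi_\nu(\xi_1)^2=1$ that separates the two signs of $\xi_1$ away from the origin. For the piece near $\xi_1=0$, the operator $(\psi_\nu F)^w$ is uniformly bounded. For the other pieces we take $\psi_\nu=\psi(\pm2^{-j}\xi_1)$, with $j\ge0$ and $0\le\psi\in C_0^\infty((0,\infty))$. Then
\[
\CC(\psi_\nu F)=\CC_{2^{-j}}(b_\nu),\qquad b_\nu=c(t,x,2^jh\xi)\,\xi_1\psi(\pm\xi_1).
\]
The symbol $b_\nu$ vanishes unless $2^jh\le C$, so its $X$-derivatives are uniformly bounded. It has one sign, so Proposition \ref{sign} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{var}]
Let $F=h^{-1}b(t,h^{1/2}X)$, so that $|\p_X^\alpha F|\le C_\alpha h^{(|\alpha|-2)/2}$. We shall fix first a small $\eps>0$ and then a large $K\geq1$. We may assume that $h\le K^{-2}$, since otherwise $F^w=\OO(K^2)$. Following \cite{BF}, put
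\[
R(X)=\max_{t\in I}\big(K^4+F(t,X)^2+|\nabla_XF(t,X)|^4\big)^{1/4}.
\]
Then $K\le R\le Ch^{-1/2}$. Differentiating the expression under the maximum shows that $R$ is Lipschitz, uniformly in $K$ and $h$. Thus $g=R^{-2}|dX|^2$ is slowly varying and temperate with uniform constants, $h_g=R^{-2}\le K^{-2}$, and $F$ is bounded in $S(R^2,g)$.

By \cite[Section 18.4]{H}, there are points $X_\nu$, with $R_\nu=R(X_\nu)$, such that the balls $|X-X_\nu|\le\eps R_\nu$ have bounded overlap and carry symbols $\varphi_\nu$ and $\psi_\nu\ge0$ with $\sum\varphi_\nu^2=1$ and $\psi_\nu\varphi_\nu=\varphi_\nu$. Their bounds in $S(1,g)$ depend on $\eps$ but not on $K$. The calculus gives $\sum(\varphi_\nu^w)^2=1+\OO_\eps(K^{-2})$, so (\ref{frame}) holds when $K$ is large. It remains to bound $\CC(\psi_\nu F)$.

Set
\[
b_\nu(t,Y)=R_\nu^{-2}F(t,X_\nu+R_\nu Y),\qquad\tilde b_\nu(t,Y)=\psi_\nu(X_\nu+R_\nu Y)\,b_\nu(t,Y),\qquad h_\nu=R_\nu^{-2}.
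\]
Then $\CC(\psi_\nu F)=\CC_{h_\nu}(\tilde b_\nu)$. For $|Y|\le2$, all $Y$-derivatives of $b_\nu$ have bounds independent of $\eps$ and $K$. The symbols $\tilde b_\nu$ are supported in $|Y|\le\eps$, and their bounds depend on $\eps$. If $R_\nu\le2K$, then $h_\nu^{-1}\le4K^2$ and we are done.

Otherwise, let $t_\nu$ attain the maximum defining $R(X_\nu)$, and put $\beta=b_\nu(t_\nu,\cdot)$. Then
\[
\beta(0)^2+|\nabla\beta(0)|^4\ge\tfrac{15}{16},\qquad\beta\,\tilde b_\nu\ge0,
\]
where the second inequality follows from (\ref{P}). If $\beta$ has no zero in $|Y|\le\eps$, then $\tilde b_\nu$ has one sign, and Proposition \ref{sign} applies. If $\beta(Y_0)=0$ with $|Y_0|\le\eps$, then $|\beta(0)|\le C\eps$, and hence $|\nabla\beta(Y_0)|\ge1/4$ for small $\eps$. The number $\eps_1$ given by Proposition \ref{hyper} at $Y_0$ does not depend on $\eps$ or $K$. That proposition therefore applies once $2\eps\le\eps_1$.
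\end{proof}

\section{Transfer of \texorpdfstring{$L^p$}{Lp}-Bounds under Condition (P)}

Assume (\ref{simple}). Put $d=n-1$, and write the position as $(t,y)\in\R\times\R^d$, the momentum as $(\tau,\eta)$, and $X=(y,\eta)$. After an affine change of coordinates, $\p_\tau p_0(\rho_0)\ne0$ and $\rho_0$ lies over $(t,X)=(0,X_0)$. The Malgrange preparation theorem gives
\begin{equation}\label{factor}
p_0=e\cdot\big(\tau+a(t,X)+ib(t,X)\big)\quad\text{near }\rho_0,
\end{equation}
with $e\ne0$ and real $a,b\in C_0^\infty(\R^{1+2d})$. The curvature rank equals the rank of $\p_\eta^2(a+ib)(0,X_0)$. The next result requires no curvature.

\begin{proposition}\label{transfer}
Suppose that {\rm(P)} holds near $\rho_0$. Let $s\in\R$, $2<p\le\infty$ and $\delta\ge0$. If the real symbol $\tau+a+sb$ satisfies $E(p,\delta)$ at $\rho_0$, then $P$ satisfies (\ref{strong}) for some $\chi$ equal to $1$ near $\rho_0$.
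\end{proposition}

\begin{proof}
Let $\kappa_t$ be the Hamilton flow of $a_s=a+sb$ on $\R^{2d}$, starting at $t=0$. Let $Q=hD_t+\Op{a_s}$, and let $U(t)$ be the unitary solution of $QU=0$ with $U(0)=1$. The function $(1-is)(\tau+a+ib)$ has real part $\tau+a_s$. Where this vanishes, its imaginary part is $(1+s^2)b$. By (P), there are therefore a small interval $I$ centered at $0$ and a cutoff $\theta\ge0$, equal to $1$ near $X_0$, such that
\[
\tilde b(t,X)=\theta(X)\,b(t,\kappa_tX)
\]
satisfies (\ref{P}). The symbol of $\tilde P=Q+(i-s)\Op{\tilde b(t,\kappa_t^{-1}X)}$ equals $p_0/e$ near $\rho_0$. By Egorov's theorem,
\begin{equation}\label{conj}
\frac ih\,U^*\tilde PU=\p_t+\sigma h^{-1}\Op{\tilde b}+\OO_{L^2\to L^2}(1),\qquad\sigma=-1-is,\quad t\in I.
\end{equation}

Choose real cutoffs $\vartheta(t)$ and $\theta_1(X)$ with small supports, equal to $1$ near $0$ and $X_0$ respectively. Put $W(t)=\vartheta(t)\Op{\theta_1}U(t)$. We claim that
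\begin{equation}\label{free}
\norm{W(t)f}_{L^p(\R^n)}\le Ch^{-\delta}\norm f,\qquad f\in L^2(\R^d).
\end{equation}
Let $\chi_0$ be the cutoff in the assumed estimate for $Q$. If the supports are small enough, then $|\tau+a_s|\ge c\br\tau$ on the support of $(1-\chi_0)\vartheta\theta_1$. Each step of the elliptic parametrix construction for $Q$ on this set gains a factor $h\br\tau^{-1}$. Since $QUf=0$, we get $(1-\Op{\chi_0})Wf=\OO(h^\infty)\norm f$ in every Sobolev space. Also $QWf=[Q,\vartheta\Op{\theta_1}]Uf=\OO(h)\norm f$ in $L^2(\R^n)$. So the assumed estimate gives (\ref{free}).

Next we extend (\ref{free}) to
\begin{equation}\label{Vp}
\norm{W(t)z(t)}_{L^p(\R^n)}\le Ch^{-\delta}\norm z_{\mathcal V},\qquad z\in\mathcal V,
\end{equation}
by the stopping time argument used in \cite{KT}. Let $\norm z_{\mathcal V}=1$ and $l\ge0$. Starting at the left endpoint of $I$, define successively $t_{j+1}=\inf\{t>t_j:\norm{z(t)-z(t_j)}>2^{-l}\}$. By right-continuity each increment has norm at least $2^{-l}$, so there are at most $4^l$ of them. Let $z_l$ be the step function equal to $z(t_j)$ from $t_j$ until the next stopping time, and let $z_{-1}=0$. Then $z_l\to z$ uniformly. The difference $z_l-z_{l-1}$ has $\OO(4^l)$ steps, with values of norm $\OO(2^{-l})$. Applying (\ref{free}) on each step gives
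\[
\norm{W(z_l-z_{l-1})}_{L^p}\le Ch^{-\delta}2^{-l}4^{l/p}.
\]
This is summable because $p>2$, and (\ref{Vp}) follows. By duality,
\begin{equation}\label{Vdual}
\norm{W(t)^*f(t)}_*\le Ch^{-\delta}\norm f_{L^{p'}(\R^n)},\qquad f\in\mathcal S(\R^n).
\end{equation}

Finally, let $\chi$ be supported so close to $\rho_0$ that, near its support, $\vartheta=\theta_1=1$ and the symbol of $\tilde P$ is $p_0/e$. Put $v(t)=U(t)^*\vartheta(t)(\Op\chi u)(t)$. The calculus gives
\[
\tilde PUv=\Op{\chi/e}(f_1+f_2)+\OO_{L^2}(h)\norm u_{L^2}.
\]
The operator $\Op{\chi/e}$ is uniformly bounded on $L^{p'}$. It differs from $\vartheta\Op{\theta_1}\Op{\chi/e}$ by $\OO_{\mathcal S'\to\mathcal S}(h^\infty)$, and $U^*\vartheta\Op{\theta_1}=W^*$. Hence (\ref{conj}), (\ref{Vdual}) and Proposition \ref{var} imply
\[
\norm v_{\mathcal V}\le C\big(\norm u_{L^2}+h^{-1}\norm{f_1}_{L^2}+h^{-1-\delta}\norm{f_2}_{L^{p'}}\big).
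\]
Since $\Op\chi u=Wv+\OO_{\mathcal S}(h^\infty)\norm u_{L^2}$, the result follows from (\ref{Vp}).
\end{proof}

Suppose that the curvature rank is $\ell$. Then some $\ell\times\ell$ minor of $\p_\eta^2(a+sb)(0,X_0)$ is a polynomial in $s$ that does not vanish at $s=i$. So there is a real $s$ for which $\tau+a+sb$ has curvature rank at least $\ell$. (A real parameter is used in the same way in \cite[Section 3]{KT}.) With $\ell=n-1$, Proposition \ref{transfer} and (\ref{real}) prove Theorem \ref{main}(a), the case $p=2$ being trivial.

We can now also prove the sufficiency of (P) in Theorem \ref{diff}. Cut off the coefficients of $A$ outside a neighborhood of $K$, and let $p=2n/(n-2)$. Taking $\ell=n-2$, we find that $h^kA$ satisfies $E(p,1/2)$ at all points with $x$ near $K$ and $\xi\ne0$. Let $u=\sum u_j$ be a Littlewood--Paley decomposition of $u\in C_0^\infty(K)$. With $h=2^{-j}$, a finite partition of unity gives
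\[
\norm{u_j}_{L^p}\le C2^{j/2}\big(\norm{u_j}_{L^2}+2^{j(1-k)}\norm{Au_j}_{L^2}\big)+C_N2^{-jN}\norm u_{L^2}.
\]
The commutators of $A$ with the dyadic cutoffs form an $\ell^2$-valued operator of order $k-1$. Hence $\sum2^j\norm{Au_j}_{L^2}^2\le C(\norm{Au}_{H^{1/2}}^2+\norm u_{H^{k-1/2}}^2)$. Since $2\le p<\infty$, we have $\norm u_{W^{k-1,p}}^2\le C\sum4^{j(k-1)}\norm{u_j}_{L^p}^2$, and (\ref{str}) follows.

\section{The Conclusion of the Proofs of Theorems \ref{main} and \ref{diff}}

We keep the notation (\ref{factor}) and put $\lambda=a+ib$. A Gaussian beam of unit length saturates Sogge's bound for $p\le p_*$. We shall show that if $\Pb$ fails, there are arbitrarily short beams of the same width. The construction is a first order version of that of Moyer and H\"ormander, and it uses the Bony--Brezis argument on flow-invariant sets; see \cite[Section 26.4]{H} for both. We give the details because we need constants that are independent of the length of the beam.

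\begin{proposition}\label{beam}
Suppose that $\Pb$ does not hold near $\rho_0$, and let $\mathcal W$ be a bounded open neighborhood of $(0,X_0)$. Then there are a point $(t_*,X_*)\in\mathcal W$ and a complex symmetric matrix $\Gamma$ with $\Im\Gamma>0$ having the following property. Every neighborhood of $(t_*,X_*)$ contains a curve $(t,y(t),\eta(t))$, defined on a compact interval $J$, for which a phase
\[
\Phi(t,y)=\omega(t)+\eta(t)\cdot z+\tfrac12\Gamma z\cdot z,\qquad z=y-y(t),
\]
satisfies
\begin{equation}\label{eik}
\p_t\Phi+\lambda+\lambda_y\cdot z+\lambda_\eta\cdot\Gamma z=0,
\end{equation}
with $\lambda$ and its derivatives evaluated on the curve. Moreover $\Im\omega\ge0$ on $J$, $\Im\omega>0$ at both ends of $J$, and $\omega$ vanishes at an interior point. The derivatives of $y(t)$, $\eta(t)$ and $\omega(t)$ have bounds independent of $J$.
\end{proposition}

\begin{proof}
Write $\Gamma=\Gamma_1+i\Gamma_2$. Equation (\ref{eik}) is equivalent to
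\begin{equation}\label{ode}
\dot y=a_\eta+\zeta,\quad\dot\eta=-a_y+\Gamma_1\zeta+\Gamma_2b_\eta,\quad\dot\omega=\eta\cdot\dot y-\lambda,\qquad\text{where }\zeta=\Gamma_2^{-1}(b_y+\Gamma_1b_\eta).
\end{equation}
Let $Z_\Gamma$ be the vector field in $(t,X)$ given by $\dot t=1$ and the first two equations. We have $\Im\dot\omega=-b$. It therefore suffices to find integral curves of $Z_\Gamma$, arbitrarily close to one point, that start in $\{b>0\}$ and end in $\{b<0\}$. On such a curve $\Im\omega$ attains its minimum only in the interior, and we normalize $\omega$ to vanish at a minimum point. With $Z_0=\p_t+H_a$, a computation gives
\[
Z_\Gamma b=Z_0b+\Gamma_2\zeta\cdot\zeta+\Gamma_2b_\eta\cdot b_\eta.
\]

Suppose first that $b=0$ and $Z_0b<0$ at some point $(t_*,X_*)\in\mathcal W$. If $b_\eta\ne0$ there, choose $\Gamma_1$ with $\Gamma_1b_\eta=-b_y$ and take $\Gamma_2$ small. If $b_\eta=0$, take $\Gamma_2$ large. In both cases $Z_\Gamma b<0$ at this point, and short arcs of the integral curve through it have the required property.

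We may now assume that $Z_0b\ge0$ on $\mathcal W\cap\{b=0\}$. Take $(t_*,X_*)=(0,X_0)$ and $\Gamma=i\,\mathrm{Id}$, so that
\[
Z:=Z_\Gamma=Z_0+\nabla_Xb\cdot\nabla_X.
\]
Let $B_r$ be the open ball of radius $r$ about $(0,X_0)$. Suppose, for a contradiction, that for some $r$ with $B_{4r}\subset\mathcal W$ no integral curve of $Z$ in $B_{4r}$ goes from $\{b>0\}$ to $\{b<0\}$. Let $\Sigma$ be the closure of the set of points reached from $B_{4r}\cap\{b>0\}$ by forward integral curves of $Z$ within $B_{4r}$. Then
\[
B_{4r}\cap\{b>0\}\subset\Sigma\subset\{b\ge0\},
\]
and the forward flow of $Z$ keeps each point of $\Sigma\cap B_{4r}$ in $\Sigma$ for a short time.

Since $\Pb$ fails, some integral curve $\gamma$ of $Z_0$ in $B_r$ starts in $\{b>0\}$ and ends in $\{b<0\}$. Suppose that $\gamma(t)\notin\Sigma$. Let $\varpi$ be a nearest point of $\Sigma$, and put $\nu=\gamma(t)-\varpi$. Then $\varpi\in B_{3r}$, and the open ball with center $\gamma(t)$ and radius $|\nu|$ misses $\Sigma$. It follows that $Z(\varpi)\cdot\nu\le0$, that $b\le0$ on this ball, and that $b(\varpi)=0$. We claim that $Z_0(\varpi)\cdot\nu\le0$. If $\nabla_Xb(\varpi)=0$, this holds because $Z_0(\varpi)=Z(\varpi)$. Otherwise $\nu=-c\nabla_{t,X}b(\varpi)$ with $c>0$, and $Z_0(\varpi)\cdot\nu=-c\,Z_0b(\varpi)\le0$.

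Consequently the upper right derivative of $D(t)=\operatorname{dist}(\gamma(t),\Sigma)^2$ is at most
\[
2\big(Z_0(\gamma(t))-Z_0(\varpi)\big)\cdot\nu\le CD(t).
\]
This derivative is zero when $\gamma(t)\in\Sigma$. Since $D$ vanishes initially, Gronwall's inequality shows that $\gamma$ stays in $\Sigma$. This is impossible, because $\gamma$ ends in $\{b<0\}$.
\end{proof}

For such a phase, let $\vartheta\geq0$ be a cutoff supported in the interior of $J$ and equal to $1$ near $\{\Im\omega=0\}$. In the next two proofs, $c$ and $C$ are independent of $J$, while $h$ is small depending on $J$.

\begin{proof}[Proof of Theorem \ref{main}(b) and (c)]
We may assume that (\ref{E}) holds for $P=hD_t+\Op\lambda$ with $\delta=\delta(p)$. Suppose that $\Pb$ fails. Choose $\mathcal W$ so small that $\chi=1$ near all points with $(t,X)\in\mathcal W$ and $\tau=-a(t,X)$. Put $u=\vartheta e^{i\Phi/h}$. Since $\Im\omega$ has a double zero, $\norm u_{L^2}\ge ch^{n/4}$.

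For fixed $t$, expand $\lambda$ to first order at $(y(t),\eta(t))$. The quantization of the affine part multiplies $e^{i\Phi/h}$ by $\lambda+\lambda_y\cdot z+\lambda_\eta\cdot\Gamma z$. After a phase space translation and a dilation by $h^{1/2}$, the remainder becomes $h$ times a symbol bounded in $S(\br X^2)$, acting on a multiple of the fixed Gaussian $e^{i\Gamma z\cdot z/2}$. The term containing $\vartheta'$ is exponentially small. By (\ref{eik}), we conclude that
\[
\norm{Pu}_{L^2}\le Ch\norm u_{L^2}.
\]
The semiclassical wavefront set of $u$ lies in the graph of $d\Phi$ over $\{\Im\Phi=0\}$. There $z=0$, $b=0$ and $\p_t\Phi=-a$. Hence $\Op\chi u=u+\OO_{\mathcal S}(h^\infty)$, and (\ref{E}) gives $\norm u_{L^p}\le Ch^{-\delta(p)}\norm u_{L^2}$. On the other hand, Gaussian integration in $y$ and H\"older's inequality in $t$ give
\[
\frac{\norm u_{L^p}}{\norm u_{L^2}}=c\,h^{-\frac{n-1}2(\frac12-\frac1p)}\frac{\norm{\vartheta e^{-\Im\omega/h}}_{L^p(J)}}{\norm{\vartheta e^{-\Im\omega/h}}_{L^2(J)}}\ge c\,h^{-\delta(p)}|J|^{\frac1p-\frac12}.
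\]
This is a contradiction when $J$ is short, which proves (b).

The map $(x,\xi)\mapsto(x,-\xi)$ reverses the symplectic form, and with it the orientation of bicharacteristics. So for an even or odd symbol, $\Pb$ near both points $(x_0,\pm\xi_0)$ is equivalent to (P) near either of them. Thus (c) follows from (a) and (b).
\end{proof}

\begin{proof}[Proof of the necessity of {\rm(P)} in Theorem \ref{diff}]
If (P) fails near some characteristic point, then by the last observation $\Pb$ fails near some characteristic point $\rho_0$. As $a_k$ is a polynomial in $\xi$, we can take $e$ and $\lambda$ in (\ref{factor}) to be holomorphic in the momentum near $\xi_0$. Euler's identity and $\p_\tau a_k\ne0$ show that $\eta\ne0$ at $\rho_0$. Apply Proposition \ref{beam} with $\mathcal W$ small. Write $X_*=(y_*,\eta_*)$, and fix a small ball $\mathcal B$ about $y_*$ and a cutoff $\vartheta_0\in C_0^\infty(\mathcal B)$ equal to $1$ near $y_*$. For curves close to $(t_*,X_*)$, equation (\ref{eik}) and the form of $\Phi$ give
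\begin{equation}\label{phase}
|a_k(x,d\Phi(x))|\le C|z|^2\le C\Im\Phi,\qquad\eta_*\cdot\p_y\Re\Phi\ge c,\qquad x=(t,y)\in J\times\mathcal B.
\end{equation}

Let $v(s)$ be the measure of $\{x\in J\times\mathcal B:|\Phi(x)|\le s\}$. On this set $|z|\le Cs^{1/2}$, and each line parallel to $\eta_*$ meets it in a set of length $\OO(s)$. Also $\Phi$ has an interior zero. Hence, for small $s$,
\begin{equation}\label{vol}
cs^n\le v(s)\le C|J|s^{n/2}.
\end{equation}
In particular $s^{-n-1}v(s)\to\infty$ as $s\to0$. So there are arbitrarily small $h$ such that $v(s)\le2(s/h)^{n+1}v(h)$ for all $s\ge h$. For these $h$ and $N=n+1$, a dyadic decomposition gives
\[
\int_{J\times\mathcal B}\br{\Phi/h}^{-2N}dx\le Cv(h).
\]

Put $u=\vartheta(t)\vartheta_0(y)(i+\Phi/h)^{-N}$, and note that $|i+\Phi/h|\ge\br{\Phi/h}$. Terms in which a derivative falls on a cutoff are $\OO_J(h^N)$, which is negligible by (\ref{vol}). Up to such terms, (\ref{phase}) yields
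\[
|\p^\alpha u|\le Ch^{-|\alpha|}\br{\Phi/h}^{-N}\quad(|\alpha|\le k),\qquad|\p^\alpha Au|\le Ch^{1-k-|\alpha|}\br{\Phi/h}^{-N}\quad(|\alpha|\le1).
\]
By interpolation, the right side of (\ref{str}) is at most $Ch^{1/2-k}v(h)^{1/2}$. Where $|\Phi|\le h$ we have $|(\eta_*\cdot\p_y)^{k-1}u|\ge ch^{1-k}$, so the left side is at least $ch^{1-k}v(h)^{1/2-1/n}$. Thus (\ref{str}) implies $v(h)\ge ch^{n/2}$. This contradicts (\ref{vol}) when $J$ is short.
\end{proof}

The last construction adapts the mechanism of Lerner's counterexample to $L^2$ solvability under condition $(\Psi)$ \cite{L}. The operators $i\p$ and $i\p+\varphi'$ are ordered when $\varphi'\ge0$. Nevertheless, one function can lie almost in the positive spectral subspace of the first and almost in the negative spectral subspace of the second.

\begin{proof}[Proof of Theorem \ref{main}(d)]
We take $\rho_0=0$, $p_1=0$, and
\[
p_0=\tau+|\eta|^2+ib(t,y-2t\eta,\eta),\qquad b=\sum_{j\ge1}\theta_j(\eta_1)\,\alpha_j(t)\big(y_1+1_{\{t>0\}}h_j\varphi_j'(\eta_1)\big).
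\]
Here $0\le\theta_j\in C_0^\infty((2^{-j-1},2^{-j}))$ equals $1$ on some interval, $0\le\alpha_j\in C_0^\infty((-1,1)\setminus0)$, and $\varphi_j$ is smooth and non-decreasing. We shall arrange that
\begin{equation}\label{small}
\norm{\theta_j\alpha_j}_{C^j}\le2^{-j},\qquad h_j\norm{\theta_j\alpha_j\varphi_j'}_{C^j}\le2^{-j}.
\end{equation}
Then $p_0\in S(\br{(x,\xi)}^2)$. As $b$ is flat at $\eta_1=0$, the curvature rank at $0$ is $n-1$. Along bicharacteristics of $\Re p_0$, the quantities $y-2t\eta$ and $\eta$ are constant. On each of these curves $\Im p_0$ is therefore the product of a non-negative function and a non-decreasing function of $t$, so $\Pb$ holds.

Let $v\in C_0^\infty(\R^{1+d})$ be supported in the interior of $\{\theta_j(\eta_1)=1\}$, and put
\[
u(t,y)=(2\pi h)^{-d/2}\int e^{i(y\cdot\eta-t|\eta|^2)/h}v(t,\eta)\,d\eta.
\]
Egorov's theorem is exact for $|\eta|^2$. Hence, for $h=h_j$,
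\[
\norm u_{L^2}=\norm v_{L^2},\qquad h^{-1}\norm{Pu}_{L^2}=\norm{L_jv}_{L^2},\qquad L_j=\p_t-\alpha_j(t)\big(i\p_{\eta_1}+1_{\{t>0\}}\varphi_j'\big).
\]

Fix $j$. Choose $0\le g\in C_0^\infty(\R^d)$ with $\norm g=1$, supported in the interior of $\{\theta_j(\eta_1)=1,\ |\eta|\le2^{-j}\}$. Then choose $0<T\le2^{-j}$ with $T^{1/2}\le j^{-1}\int g$. Let $f\in C_0^\infty((-T,T);[0,1])$ equal $1$ on $[-T/2,T/2]$ and be monotone on each half-line. Let $\zeta\in C^\infty(\R;[0,1])$ equal $0$ for $t\le T/4$ and $1$ for $t\ge T/2$. Put
\[
\alpha_j=\frac{|f'|}{M(f+\eps)},\qquad v=f(t)\Big((1-\zeta(t))e^{-iM\eta_1}+\zeta(t)e^{i\varphi_j(\eta_1)+iM\eta_1}\Big)g(\eta).
\]
The first exponential is an eigenfunction of $i\p_{\eta_1}$ with eigenvalue $M$. The second is an eigenfunction of $i\p_{\eta_1}+\varphi_j'$ with eigenvalue $-M$. It follows that
\[
\norm{L_jv}_{L^2}\le\Big\|\frac{\eps f'}{f+\eps}\Big\|_{L^2}+\frac{\norm{f'}_{L^2}\norm{\p_{\eta_1}g}}M+\norm{\zeta'}_{L^2}\norm{(e^{i\varphi_j+2iM\eta_1}-1)g}.
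\]
We make each term smaller than $T^{1/2}/3$. For the first, take $\eps$ small and use dominated convergence. For the second, take $M$ large, and large enough for the first inequality in (\ref{small}). For the third, approximate $-2M\eta_1$ uniformly on $\supp g$ by a step function. Add multiples of $2\pi$ to its values to make it non-decreasing, and let $\varphi_j$ be a sufficiently fine mollification of the result. We now have $\norm v_{L^2}+\norm{L_jv}_{L^2}\le3T^{1/2}$.

The function $v$ does not depend on $h$. For small $h$, on the set where $|t|\le h/2$ and $|y-(hM,0,\dots,0)|\le h/2$, the integrand defining $u$ has argument in $[-1,1]$. Thus, for $p\ge p_*$,
\[
\norm u_{L^p}\ge c\,h^{\frac np-\frac{n-1}2}\int g\ge c\,j\,h^{-\delta(p)}T^{1/2},
\]
with $c$ depending only on $n$. As $h\to0$, the family $u$ is microlocalized within distance $\OO(2^{-j})$ of the origin. Let $\chi_l=\chi_0(2^l\,\cdot)$, where $\chi_0\in C_0^\infty(\R^{2n})$ equals $1$ on a large ball. We choose $h_j\le2^{-j}$ so small that the lower bound above and (\ref{small}) hold, and that
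\[
\norm{(1-\Op{\chi_l})u}_{L^2\cap L^\infty}\le T^{1/2},\qquad h=h_j,\quad0\le l\le j.
\]
If $E(p,\delta(p))$ held at $0$, it would hold with some cutoff $\chi_l$. Our estimates would then give $cj\le C$ for all large $j$, which is absurd.
\end{proof}

\section{Dispersion at Double Characteristics}

To reach the endpoint in Theorem \ref{double}, we prove a dispersive estimate for the semigroup generated by $P$. We begin with the evolution of one coherent state, using the FBI transform of Section 2 with $d=n$. Phase space bounds of this kind go back to Tataru \cite{Ta}; see also \cite{KT}. We include a proof of the form we need.

\begin{proposition}\label{packet}
Let $G=F+iA\in C_0^\infty(\R^{2n})$, where $F\ge0$ and $A$ are real and both satisfy (\ref{two}). Let $Y(s)=(x(s),\xi(s))=\exp(sH_A)Y$ and $D(s)=\int_0^sF(Y(s'))\,ds'$. Then, for every $N$,
\[
|e^{-G^w}\phi_Y(x)|\le C_N\big(1+|x-x(1)|^2+D(1)\big)^{-N},
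\]
where $C_N$ depends only on $n$, $N$ and the constants in (\ref{two}).
\end{proposition}

\begin{proof}
Let $u=e^{-sG^w}\phi_Y\in\mathcal S$, $\tilde u=\T u$ and $Z=X-Y(s)$. For a small $\eps>0$ put
\[
M=\big(1+\eps^2(|Z|^2+D(s))\big)^N,\qquad\mathcal E(s)=\int M|\tilde u|^2dX,\qquad\mathcal D(s)=\int FM|\tilde u|^2dX.
\]
Uniformly in $\eps\le1$ we have
\begin{equation}\label{M}
M(X)\le C\br{X-X'}^{2N}M(X'),\qquad|\nabla M|\le C\min(\eps,\br Z^{-1})M.
\end{equation}
Write $A=A_1+A_2$, where $A_1$ is the affine Taylor polynomial at $Y(s)$, so that $|\nabla A_2|\le C|Z|$. In the identity
\[
\mathcal E'=\int\p_sM\,|\tilde u|^2dX-2\Re(G^wu,\T^*M\T u),
\]
the contribution of $A_1$ is exactly $\int(H_{A_1}M)|\tilde u|^2dX$. It cancels the part of $\p_sM$ that comes from the motion of $Y(s)$. Since $F(Y(s))\le2F(X)+C|Z|^2$, the rest of $\p_sM$ contributes at most $C\eps^2\mathcal D+C\mathcal E$.

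If $r\in S(1)$, then $\T r^w\T^*$ has a kernel that is $\OO(\br{X-X'}^{-\infty})$. So we may replace $F^w$ and $A_2^w$ by $\T^*F\T$ and $\T^*A_2\T$, at the cost of $\OO(\mathcal E)$. Because $\Pi\tilde u=\tilde u$, the resulting terms are
\begin{align*}
\Re(F\tilde u,\Pi M\tilde u)&=\mathcal D+\Re(F\tilde u,[\Pi,M]\tilde u)\ge\mathcal D-C\eps(\mathcal D+\mathcal E),\\
|\Im(A_2\tilde u,\Pi M\tilde u)|&=|\Im([A_2,\Pi]\tilde u,[M,\Pi]\tilde u)|\le C\mathcal E.
\end{align*}
Both inequalities follow from Schur's test and (\ref{M}). The first also uses that $(1+F)^{1/2}$ is Lipschitz. In the second, the factor $\br Z$ from $\nabla A_2$ cancels the factor $\br Z^{-1}$ from $\nabla M$. Fixing $\eps$ small, we obtain $\mathcal E'\le C\mathcal E$, and hence $\mathcal E(1)\le C\mathcal E(0)\le C$. Since $N$ is arbitrary, the pointwise bound follows from $u=\T^*\tilde u$ and the Cauchy--Schwarz inequality.
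\end{proof}

Now let $p_0$ be as in Theorem \ref{double}. Phase space translations preserve $L^p$-norms, so we may take $\rho_0=0$. After multiplying by a cutoff, we may also assume that $p_0\in C_0^\infty$, $\Re p_0\ge0$ everywhere, and $P=\Op{p_0}$. By the sharp G\aa rding inequality,
\[
S(t)=e^{-t(P/h+C_0)},\qquad t\ge0,
\]
is a contraction semigroup for a suitable $C_0\ge0$. Let $\psi\in C_0^\infty(\{|x|<r\})$ be real and equal to $1$ near $0$, and put $B=\psi(hD)\psi(x)$.

\begin{proposition}\label{disp}
If $r$ and $t_0$ are small, then
\[
\norm{B^*S(t)B}_{L^1\to L^\infty}\le C(ht)^{-n/2},\qquad0<t\le t_0.
\]
\end{proposition}

\begin{proof}
For $t\le h$ this follows from $\norm B_{L^1\to L^2}\le Ch^{-n/2}$. Let $h\le t\le t_0\le1$. Since $B^*$ is uniformly bounded on $L^\infty$, it suffices to bound the kernel of $S(t)B$. Put $\Lambda=(t/h)^{1/2}\ge1$. Dilation by $(ht)^{1/2}$ turns $tP/h$ into $G^w$, where
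\[
G(x,\xi)=F+iA=\frac th\,p_0\big((ht)^{1/2}x,\xi/\Lambda\big),\qquad|\p_x^\alpha\p_\xi^\beta G|\le C_{\alpha\beta}t^{|\alpha|}\quad(|\alpha|+|\beta|\ge2).
\]
We must show that $e^{-G^w}f$ is uniformly bounded when $f=\psi(D/\Lambda)\delta_y$ and $|y|\le r(ht)^{-1/2}$.

Integration by parts gives
\[
|\T f(y',\eta)|\le C_N\br{y'-y}^{-N}\br{(|\eta|-r\Lambda)_+}^{-N}.
\]
Let $\mathcal G=\{|y'|<2r(ht)^{-1/2},\ |\eta|<2r\Lambda\}$. As $(ht)^{-1/2}\ge\Lambda$, the integral of $|\T f|$ over the complement of $\mathcal G$ is bounded. We expand $f=\T^*\T f$ in coherent states. By Proposition \ref{packet}, the complement of $\mathcal G$ contributes $\OO(1)$, and it is enough to prove that
\begin{equation}\label{etaint}
\int_{|\eta|<2r\Lambda}|e^{-G^w}\phi_{(y',\eta)}(x)|\,d\eta\le C,\qquad|y'|<2r(ht)^{-1/2},\quad x\in\R^n.
\end{equation}

Fix $y'$, let $Y(s)=\exp(sH_A)(y',\eta)$, and define the complex velocity
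\[
\Xi(\eta)=\int_0^1\p_\xi G(Y(s))\,ds\in\C^n.
\]
Then $\Im\Xi=x(1)-y'$, while $|\nabla F|\le CF^{1/2}$ gives $|\Re\Xi|\le CD(1)^{1/2}$. By Proposition \ref{packet}, the integrand in (\ref{etaint}) is therefore at most $C_N\br{\Xi(\eta)-i(x-y')}^{-N}$.

If $t_0$ is small compared with $r$, the trajectories stay in the convex set $\frac32\mathcal G$. On this set $\p_\xi^2G=\p_\xi^2p_0(0)+\OO(r)$. Consider two trajectories whose initial momenta differ by $\Delta\eta$. By Gronwall's inequality they stay within $C|\Delta\eta|$ of each other. Second derivatives of $G$ that involve $x$ are $\OO(t_0)$, so the momenta differ by $\Delta\eta+\OO(t_0|\Delta\eta|)$ for $0\le s\le1$. Hence
\[
\Delta\Xi=\p_\xi^2p_0(0)\Delta\eta+\OO\big((r+t_0)|\Delta\eta|\big).
\]
As $\p_\xi^2p_0(0)$ is invertible, $|\Delta\Xi|\ge c|\Delta\eta|$ for small $r$ and $t_0$. The set of $\eta$ for which $|\Xi(\eta)-i(x-y')|\le R$ thus has measure $\OO(R^n)$. This proves (\ref{etaint}).
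\end{proof}

\begin{proof}[Proof of Theorem \ref{double}]
The usual $TT^*$ argument would involve $S(t)S(t')^*$, which we have not estimated. We avoid it by means of Sz.-Nagy's dilation theorem \cite[Chapter I]{SF}. That theorem provides a Hilbert space $\mathcal K$, an isometry $\iota:L^2\to\mathcal K$, and a unitary group $\mathcal U(t)$ on $\mathcal K$ with $S(t)=\iota^*\mathcal U(t)\iota$ for $t\ge0$. The operators
\[
W(t)=1_{[0,t_0]}(t)\,B^*\iota^*\mathcal U(t):\mathcal K\to L^2
\]
are uniformly bounded, and $W(t)W(t')^*=B^*S(t-t')B$ for $0\le t'\le t\le t_0$. Proposition \ref{disp} and its adjoint give $\norm{W(t)W(t')^*}_{L^1\to L^\infty}\le C(h|t-t'|)^{-n/2}$ for all $t\neq t'$. After a rescaling of time, these are the hypotheses of Keel and Tao \cite[Theorem 1.2]{KeT}. Their theorem yields
\begin{equation}\label{KeT}
\norm{B^*S(t)f}_{L^q([0,t_0];L^p)}\le Ch^{-1/q}\norm f_{L^2},\qquad\frac1q=\frac n4-\frac n{2p},
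\end{equation}
whenever $p,q\ge2$ and $(q,p)\ne(2,\infty)$. These are the values of $p$ in the first assertion of the theorem.

For $u\in\mathcal S$ and $0\le t\le t_0$ we have
\[
B^*u=B^*S(t)u+\int_0^tB^*S(s)(P/h+C_0)u\,ds.
\]
Taking $L^p$-norms, averaging over $t$ and using (\ref{KeT}), we find
\[
\norm{B^*u}_{L^p}\le Ch^{\frac n{2p}-\frac n4}\big(\norm u_{L^2}+h^{-1}\norm{Pu}_{L^2}\big).
\]
If $\chi$ is supported close to $0$, then $\Op\chi=\Op\chi B^*+\OO_{\mathcal S'\to\mathcal S}(h^\infty)$, and the first assertion follows. The second follows from the endpoint $p=2n/(n-2)$ of the last estimate, since $\Op\chi$ has norm $\OO(h^{\frac np-\frac{n-2}2})$ from $L^{2n/(n-2)}$ to $L^p$ for all larger $p$.
\end{proof}

\end{document}
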